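# Full-dimensional invariant tori for the nonlinear wave equation with a fixed mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_{tt}-u_{xx}+mu+f(u)=0$ on $[0,\pi]$ with Dirichlet conditions. For every $m>0$ and every odd analytic $f$ with nonzero leading cubic term, we construct small invariant tori on which every mode is excited. The tori are Lagrangian, and their infinitely many frequencies are rationally independent. No external parameter is used and no value of the mass is excluded.

## 1. Introduction

Consider
$$u_{tt}-u_{xx}+mu+f(u)=0,\qquad u(t,0)=u(t,\pi)=0.\tag{1.1}$$
Here $m>0$, and $f$ is odd and real analytic near $0$, with $f'(0)=0$ and $f'''(0)\ne0$. The main example is $f(u)=\pm u^3$. We settle the question of whether (1.1) has almost periodic solutions that are not quasi-periodic.

### Previous results

Kuksin [10] and Wayne [13] began the KAM theory of wave equations. Finite-dimensional tori for (1.1) itself were constructed by Bobenko–Kuksin [5] and Pöschel [11]. Berti–Biasco [4] showed that tori of higher finite dimension accumulate on such tori, but their construction stops after finitely many steps. To my knowledge, this is the best previous result for (1.1) outside the integrable cases.

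Infinite-dimensional tori for wave equations have been obtained with infinitely many external parameters, by Bourgain [6], Cong–Yuan [8] and Cong–Li–Wu [7].

Bernier–Grébert–Robert [2] removed the external parameters for the nonlinear Schrödinger equation, using a sparse set of modes. Bernier–Procesi [3] obtained full-dimensional tori for that equation, with at most one rational relation among the frequencies. Sparse tori are also known for a perturbed mKdV equation (Wu–Yuan [14]) and for generalized Benjamin–Ono equations (Huang [9]). In these four works the linear frequencies grow at least quadratically. Those of (1.1) grow linearly.

### The result

Let $\mathbb N=\{1,2,\dots\}$, $\lambda_j=\sqrt{j^2+m}$ and $e_j=\sqrt2\sin jx$. The energy space $\mathcal E=H^1_0\times L^2$ has squared norm $\sum(\lambda_j^2u_j^2+\dot u_j^2)$ and carries the usual symplectic form $\varpi$. For each $\theta\in\mathbb T^{\mathbb N}$, the vectors
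$$\mathbf n_j=(\lambda_j^{-1}\cos\theta_j\,e_j,\,-\sin\theta_j\,e_j),\qquad \mathbf t_j=\partial_{\theta_j}\mathbf n_j$$
form an orthonormal basis of $\mathcal E$. The full-dimensional tori of the linear equation are $\theta\mapsto\sum\rho_j\mathbf n_j$ with all $\rho_j>0$.

**Theorem 1.** Fix $m$ and $f$ as above, $0<\varepsilon<1/4$ and $p_0\in\mathbb N$. There is a set $\mathcal W\subset\mathbb R^{\mathbb N}$ whose projection to the first $n$ coordinates has positive Lebesgue measure for every $n$. For each $\omega\in\mathcal W$ there is a continuous injective map $\Psi:\mathbb T^{\mathbb N}\to\mathcal E\cap(C^\infty\times C^\infty)$, with $\sup_\theta\|\Psi(\theta)\|_{C^{p_0}}\le\varepsilon$, such that:

- **(a)** For every $\theta$, the curve $(u,u_t)=\Psi(\theta+\omega t)$ solves (1.1).
- **(b)** The $\omega_j$ are rationally independent, and $|\omega_j-\lambda_j|\le\varepsilon/j$.
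- **(c)** For every $j\ge1$ there is $\rho_j>0$ with $\sup_\theta\|\rho_j^{-1}\partial_{\theta_j}\Psi-\mathbf t_j\|_{\mathcal E}\le\varepsilon/j$.
- **(d)** For every $\theta$, the closed span of the vectors $\partial_{\theta_j}\Psi(\theta)$ is Lagrangian: it equals its $\varpi$-orthogonal in $\mathcal E$.

The solutions in (a) are almost periodic and are not quasi-periodic.

As in [2, 3], the amplitudes $\rho_j$ decrease very fast, and we give no lower bound for them.

### Method

The key idea comes from [2], which builds on Pöschel's scheme [12]. Modes are opened one at a time, each with a much smaller amplitude than the previous ones. Each opening is prepared to high order, so that a crude KAM iteration suffices. A twist condition is carried from one stage to the next. The use of the Lagrangian property to express full dimension is taken from [3].

Three further arguments are needed for (1.1).

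1. We write the twist as an explicit quadratic form in the Floquet solutions. Opening a mode replaces this form by its Schur complement, up to a small error, so definiteness persists. The error has a borderline kernel $1/|j-k|$, as happens in [3], and we remove it by a cancellation.
2. Resonances among high modes are excluded by propagating strict convexity of the normal frequencies.
3. The $\lambda_j$ can be resonant; for instance $\lambda_7=5\lambda_1$ when $m=1$. An arithmetic choice of the first mode handles every $m$.

**Conventions.** The letter $\alpha$ denotes absolute exponents, which may change from line to line. Only finitely many occur. We fix an absolute integer $K\ge 3$, large compared with all of them, and put $M=4K$. No $\alpha$ depends on $K$ or on the dimension of the torus.

Derivatives of a Lipschitz function on a measurable set are those of any Lipschitz extension. They are well defined almost everywhere, and they vanish almost everywhere on the zero set of the function.

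## 2. Finite-dimensional tori and their twist

### 2.1. Setting

Let $E=\ell^2(\mathbb Z\setminus\{0\})$, with basis $(\delta_j)$, and put $\lambda_{-j}=-\lambda_j$. For $z\in E$ and $g=\sum g_je_j$, set
$$u(z)=\sum_{j\ge1}\frac{z_j+z_{-j}}{2\lambda_j}e_j,\qquad v(z)=\sum_{j\ge1}\frac{z_j-z_{-j}}2e_j,\qquad(\iota g)_{\pm j}=\pm g_j.$$
With $v=-\mathrm iu_t$ and $\Lambda_0=\operatorname{diag}(\lambda_j)$, equation (1.1) becomes
$$-\mathrm i\dot z=X(z):=\Lambda_0z+\iota f(u(z)).$$

Let $E_1$ be the domain of $\Lambda_0$. Define spaces of operators by the norms
$$\|R\|_{\mathcal B}=\sup_j|j|\,\|R\delta_j\|_E,\qquad\|R\|_{\mathcal B_1}=\|R\|_{\mathcal B}+\|\Lambda_0R-R\Lambda_0\|_{\mathcal B}.$$
The operator norm is at most $2\|R\|_{\mathcal B}$, so both spaces are algebras.

For a Banach space $Y$, let $\mathcal A_s(Y)$ consist of the functions on a torus with $\sum_\ell\|g_\ell\|_Ye^{s|\ell|}<\infty$. Since $H^1$ is an algebra, there is $c_*=c_*(m,f)>0$ with the following property. On the ball of radius $2c_*$ in $\mathcal A_s(E)$, the maps $X(z)-\Lambda_0z\in\mathcal A_s(E)$ and $X'(z)-\Lambda_0\in\mathcal A_s(\mathcal B)$ are analytic and bounded, and $|f'(u(z))|\le m/2$.

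We write $[g]$ for the mean over the angles, and $\langle g,h\rangle$ for the mean of $g\bar h$ over the angles and $x$. For functions of the angles, "$g=O(\delta)$ in $Y$" means that $\|g_\ell\|_Y\le C_p\delta(1+|\ell|)^{-p}$ for every $p$. Constants never depend on the mode indices $j,k$.

### 2.2. Families

Let $S\subset\mathbb N$ be finite. An index $j$ is *normal* if $|j|\notin S$. For $W\in E$, put $W_\psi=(W_i)_{i\in S}$ and $W_y=(W_{-i})_{i\in S}$. These are the *tangential* components.

A *model operator* $\Lambda\in\Lambda_0+\mathcal B$ is a real operator of the form
$$(\Lambda W)_\psi=AW_y,\qquad(\Lambda W)_y=0,\qquad(\Lambda W)_j=\Omega_jW_j\quad(j\text{ normal}),$$
with $\Omega_{-j}=-\Omega_j$.

Let $J_S$ change the sign of $W_\psi$, fix $W_y$, and exchange $W_j$ and $W_{-j}$ for normal $j$. Let $\Sigma_S$ change the sign of all tangential components. A triple $(z(\theta),P(\theta),\Lambda)$, with $\theta\in\mathbb T^S$, is *symmetric* if all Fourier coefficients are real and
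$$z(-\theta)=J_\emptyset z(\theta),\quad P(-\theta)=J_\emptyset P(\theta)J_S,\quad z(\theta+\pi)=-z(\theta),\quad P(\theta+\pi)=P(\theta)\Sigma_S.$$
Here $\pi$ is added to every angle. Then $u=u(z)$ is real, even in $\theta$, and *antiperiodic*, meaning $u(\theta+\pi)=-u(\theta)$. All constructions below commute with these symmetries.

A pair $(l,p)$, with $l\in\mathbb Z^{\mathbb N\setminus S}$ and $p\in\mathbb Z$, is *$S$-admissible* if
$$|l|_1\le3,\qquad\text{and}\qquad p=0\ \text{ whenever }|l|_1\ge2.$$
For $\omega\in\mathbb R^S$, put $D=-\mathrm i\,\omega\cdot\partial_\theta$.

**Definition.** A *family over $S$* consists of a compact set $\mathcal O\subset\mathbb R^S$ of positive measure and symmetric triples indexed by $\omega\in\mathcal O$, such that the following hold for some $s,\gamma,\tau>0$.

- **(F1)** The objects $z\in\mathcal A_s(E_1)$, $P^{\pm1}-I\in\mathcal A_s(\mathcal B_1)$ and $\Lambda-\Lambda_0\in\mathcal B$ are Lipschitz in $\omega$, and $\|z\|_{\mathcal A_s(E)}<c_*$.
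- **(F2)** $Dz=X(z)$ and $DP=X'(z)P-P\Lambda$.
- **(F3)** The matrices $A$ and $\Gamma=[(P^{-1}(-\mathrm i\partial_\theta z))_\psi]$ are invertible. The numbers $\kappa_j$ of §2.4 are positive.
- **(F4)** $|\Omega_j-\Omega_k|\ge\gamma|j-k|$ for normal $j,k$ of either sign.
- **(F5)** $|\omega\cdot\ell+l\cdot\Omega+p|\ge\gamma|\ell|^{-\tau}$ for all $\ell\ne0$ and all admissible $(l,p)$.

The triple $(0,I,\Lambda_0)$ is a family over $\emptyset$, with $\mathcal O$ a point of measure one.

The odd extension of $u$ solves
$$u_{xx}=-D^2u+mu+f(u)\tag{2.1}$$
on the circle, so it is smooth. We write $F_p=f^{(p)}(u)$.

### 2.3. Linear equations

For an operator-valued function $G$, let $\{G\}$ be the part of $[G]$ made of the tangential block and the normal diagonal.

**Lemma 2.** Let $\Lambda$ be a model operator satisfying (F4) and (F5), with $A$ invertible, and let $s'<s$.

1. If $G\in\mathcal A_s(E)$ and $G(-\theta)=-J_SG(\theta)$, then $(D-\Lambda)W=G$ has a unique solution $W\in\mathcal A_{s'}(E_1)$ with $W(-\theta)=J_SW(\theta)$. The matrix $A^{-1}$ enters only through $[W_y]=-A^{-1}[G_\psi]$.
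2. If $G\in\mathcal A_s(\mathcal B)$, then $DY-\Lambda Y+Y\Lambda=G-\{G\}$ has a unique solution $Y\in\mathcal A_{s'}(\mathcal B_1)$ with $\{Y\}=0$.

In Lipschitz norms, the solution operators are bounded by $C(s-s')^{-C}$ times a polynomial of absolute degree in $\gamma^{-1}$, $\|A^{-1}\|$ and the Lipschitz norm of $\Lambda-\Lambda_0$.

*Proof.* On the Fourier mode $\ell$, each operator is the sum of a diagonal operator and a commuting nilpotent operator of order at most three. The diagonal entries are $\omega\cdot\ell+l\cdot\Omega$ with $|l|_1\le2$.

For $\ell\ne0$ use (F5). For $\ell=0$ use (F4), except on the tangential components in part 1 and the entries of $\{G\}$ in part 2. In part 1, symmetry gives $[G_y]=0$ and $[W_\psi]=0$.

The norms of $E$ and $\mathcal B$ are monotone in the moduli of the entries, so we may divide entry by entry. The equations themselves then bound $\Lambda_0W$ and $\Lambda_0Y-Y\Lambda_0$. The Lipschitz bounds follow from the resolvent identity. ∎

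If $G(-\theta)=-J_SG(\theta)J_S$, then $\{G\}$ anticommutes with $J_S$. It is therefore a correction to $A$ and $\Omega$, plus a block $B$ mapping $\psi$-components to $y$-components.

For a family, put
$$L_\sigma=(D+\sigma)^2+\partial_x^2-m-F_1.$$
This operator is symmetric. By (F2), the equation $L_\sigma h=g$ is equivalent to
$$(D+\sigma-\Lambda)W=P^{-1}\iota g,\qquad h=u(PW),\quad(D+\sigma)h=v(PW).\tag{2.2}$$
Lemma 2 thus defines $L_0^{-1}$ on functions that are even in $\theta$.

Now let $\sigma=\Omega_j\pm\Omega_k\ne0$, and let $g$ be antiperiodic. The normal components of $P^{-1}\iota g$ are antiperiodic, so they have zero mean. All other divisors in (2.2) are controlled by (F4) and (F5). Hence there is a unique antiperiodic solution $h=L_\sigma^{-1}g$. Since $\sigma h=v(PW)-Dh$,
$$g=O(\delta)\text{ in }L^2\quad\Longrightarrow\quad L_\sigma^{-1}g=O(\delta/|j\pm k|)\text{ in }L^2.\tag{2.3}$$

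### 2.4. The twist form

For normal $j\ge1$, let $\hat\varphi_j=2\lambda_ju(P\delta_j)$. Then $L_{\Omega_j}\hat\varphi_j=0$, and $\hat\varphi_j-e_j=O(1)$ in $H^1$. Moreover,
$$\Omega_j(\hat\varphi_j-e_j)=2\lambda_jv((P-I)\delta_j)-D(\hat\varphi_j-e_j)+(\lambda_j-\Omega_j)e_j.\tag{2.4}$$
So $\hat\varphi_j-e_j=O(1/j)$ in $L^2$, and
$$\kappa_j:=\langle(D+\Omega_j)\hat\varphi_j,\hat\varphi_j\rangle=\lambda_j+O(1).$$
The normalized Floquet functions $\varphi_j=(\lambda_j/\kappa_j)^{1/2}\hat\varphi_j$ satisfy
$$\langle(D+\Omega_j)\varphi_j,\varphi_j\rangle=\lambda_j,\qquad\varphi_j=O(1)\text{ in }L^\infty,\qquad\varphi_j-e_j=O(1/j)\text{ in }L^2.\tag{2.5}$$

The functions $g^+=F_2\varphi_j\varphi_k$ and $g^-=F_2\varphi_j\bar\varphi_k$ are antiperiodic. Put
$$b^\pm_{jk}=\langle L_{\Omega_j\pm\Omega_k}^{-1}g^\pm,g^\pm\rangle,$$
where $j\ne k$ for the minus sign. Define the real symmetric matrix $T=T^1+T^2$, indexed by $\mathbb N\setminus S$, by
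$$T^1_{jk}=\langle F_3|\varphi_j|^2,|\varphi_k|^2\rangle+\langle L_0^{-1}(F_2|\varphi_j|^2),F_2|\varphi_k|^2\rangle,$$
$$T^2_{jk}=b^+_{jk}+b^-_{jk}\quad(j\ne k),\qquad T^2_{jj}=\tfrac12b^+_{jj}-\tfrac12\langle F_3|\varphi_j|^2,|\varphi_j|^2\rangle.$$

Set $Q=-4T/f'''(0)$. For finitely supported real $\xi$, write
$$Q(\xi)=\sum Q_{jk}\xi_j\xi_k,\qquad\|\xi\|^2=\sum\xi_j^2+\Big(\sum\xi_j\Big)^2.$$
For the family over $\emptyset$ we have $F_2=0$ and $\langle e_j^2,e_k^2\rangle=1+\delta_{jk}/2$. Hence $Q_{jk}=\delta_{jk}-4$.

## 3. Two lemmas on divisors

The first lemma uses an induction of Bernier–Grébert [1], which also appears in [2].

**Lemma 3.** Let $h_0$ and $\mu_j$, for $j$ in a subset of $\mathbb N$, be measurable real functions on a bounded set in $\mathbb R^d$. Assume $|h_0|\le L$ with $L\ge1$, and $|\mu_j|\le C_0/j$. Consider all sums
$$h=h_0\pm\mu_{j_1}\pm\dots\pm\mu_{j_t},\qquad0\le t\le3.$$
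Suppose they all satisfy $|h(\omega)-h(\omega')|\ge|\omega-\omega'|$ along one fixed coordinate direction. Then, for $0<\eta<1$, outside a set of measure $CL\eta$ they all satisfy $\operatorname{dist}(h,\mathbb Z)\ge\eta^{79}/C$. The constant $C$ depends only on $C_0$, $d$ and the diameter of the set.

*Proof.* Remove the sets where $\operatorname{dist}(h,\mathbb Z)<\eta(j_1\cdots j_t)^{-2}$. By Fubini's theorem their total measure is at most $CL\eta$.

Suppose that a lower bound $\delta$ holds for sums with $t-1$ terms. If the largest index exceeds $2C_0/\delta$, deleting that term gives the bound $\delta/2$. Otherwise we have the bound $\eta(\delta/2C_0)^{2t}$. The successive exponents of $\eta$ are $1,3,13,79$. ∎

**Lemma 4.** If $x_j-j\to0$ and $y_j\to0$, then the points $(l\cdot x+p,\ l\cdot y)$, with $(l,p)$ admissible, form a closed set. This remains true if $l$ is required to involve an index smaller than a given $N$.

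*Proof.* Take a convergent sequence, and write each $l$ as a sum of $|l|_1$ signed unit vectors. Along a subsequence, the signs are fixed and each index is constant or tends to infinity.

If no index escapes, then $p$ is bounded and we are done. If $|l|_1\ge2$, it is impossible that exactly one index escapes, because $p=0$. So in the remaining cases at most one index is constant. The escaping terms and $p$ contribute a point of $\mathbb Z\times\{0\}$ to the limit, and the limit is again admissible. ∎

## 4. Opening one mode

Take a family over $S$ and an index $N\in\mathbb N\setminus S$, and let $S'=S\cup\{N\}$. We use two hypotheses.

- **(T)** On $\mathcal O$, $Q_{NN}\ne0$ and $|Q_{jN}|\le2|Q_{NN}|$ for all $j\notin S$.
- **(H)** For almost every $\omega\in\mathcal O$,
$$\omega\cdot k+q\Omega_N+l\cdot\Omega+p\ne0$$
whenever $(k,q)\ne0$, the pair $(l,p)$ is $S'$-admissible, and either $|q|\le M$ or $l$ involves an index smaller than $N$.

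Let $\vartheta$ be the new angle, and put $c_N=2\lambda_N(\lambda_N/\kappa_N)^{1/2}$.

**Proposition 5.** Assume (T) and (H). There is a compact $\mathcal O_*\subset\mathcal O$, with complement of arbitrarily small measure, such that for all small $r_0$ there is a family $(z',P',\Lambda')$ over $S'$ with the following properties.

Its parameter set $\mathcal O'$ is the image of a subset of $\mathcal O_*\times[r_0,2r_0]$, of relative measure $1-O(r_0)$, under a map $(\omega,r)\mapsto(\omega,\omega_N)$. This map satisfies $\omega_N=\Omega_N+O(r^2)$ and $|\partial_r\omega_N|\asymp r$. With constants independent of $r_0$:

1. In $E$,
$$z'=z+rc_N\big(e^{\mathrm i\vartheta}P\delta_N+e^{-\mathrm i\vartheta}P\delta_{-N}\big)+O(r^2).$$
Also $u'-u=O(r)$ in every $C^p$. For $j\notin S'$, we have $\Omega_j'-\Omega_j=O(r^2/j)$ and $(P'-P)\delta_{\pm j}=O(r/j)$.
2. Put $\chi_j=\lambda_NQ_{jN}/(\lambda_jQ_{NN})$. Almost everywhere, for $i\in S$,
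$$\partial_{\omega_N}\Omega'_j=\chi_j+O(r),\qquad\partial_{\omega_i}\Omega_j'=\partial_{\omega_i}\Omega_j-\chi_j\partial_{\omega_i}\Omega_N+O(r).$$
3. For $\xi$ supported outside $S'$,
$$Q'(\xi)=Q(\xi)-(Q\xi)_N^2/Q_{NN}+O(r^{1/2})\|\xi\|^2.$$
4. If $(\Omega_j)_{j>\max S'}$ is strictly convex on $\mathcal O$, then $(\Omega'_j)_{j>\max S'}$ is strictly convex on $\mathcal O'$.

We construct the family and prove parts 1 and 2 in this section. Parts 3 and 4 are proved in §5. Constants may depend on the old family, on $N$ and on $\mathcal O_*$.

### 4.1. An approximate triple

Choose $\mathcal O_*$ so that, for $(k,q)\ne0$, $|q|\le M$ and $(l,p)$ admissible,
$$|\omega\cdot k+q\Omega_N+l\cdot\Omega+p|\ge c\,|(k,q)|^{-\tau}.\tag{4.1}$$
To do this for large $k$, apply Lemma 3 with $\mu_j=\Omega_j-j$, along the largest component of $k$. Take $\eta$ to be a small multiple of $|k|^{-|S|-2}$. For the finitely many other $(k,q)$, hypothesis (H) and Lemma 4 show that the infimum over $(l,p)$ is positive almost everywhere.

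Put $D_\vartheta=-\mathrm i\partial_\vartheta$ and $D^0=D+\Omega_ND_\vartheta$. Let $P^0$ have the same columns as $P$, except that
$$P^0\delta_{\pm N}=c_N\big(e^{\mathrm i\vartheta}P\delta_N\mp e^{-\mathrm i\vartheta}P\delta_{-N}\big).$$
Let $\Lambda^0$ be the model operator over $S'$ with block $A\oplus0$ and the old normal frequencies. Then $D^0P^0=X'(z)P^0-P^0\Lambda^0$.

**The torus.** We seek
$$\tilde z=z+\sum_{\nu=1}^Kr^\nu z_\nu,\qquad\omega_N=\Omega_N+\sum_{\nu=1}^{K-1}r^\nu\omega_{N,\nu},\qquad z_1=P^0\delta_{-N},$$
such that $D'\tilde z-X(\tilde z)=O(r^{K+1})$, where $D'=D+\omega_ND_\vartheta$. Since $D_\vartheta z_1=P^0\delta_N$, the equation of order $\nu\ge2$ for $z_\nu=P^0W$ is
$$(D^0-\Lambda^0)W+\omega_{N,\nu-1}\delta_N=\text{known terms}.$$
Solve it as in Lemma 2, using (4.1). The mean of component $N$ determines $\omega_{N,\nu-1}$, and we set $[W_{-N}]=0$.

The operator $D^0-X'(z)$ preserves each harmonic $e^{\mathrm iq\vartheta}$. By induction, $z_\nu$ contains only the harmonics $q=\nu,\nu-2,\dots,-\nu$, and $\omega_{N,\nu}=0$ for odd $\nu$.

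**The frame.** Expand
$$(P^0)^{-1}\big(X'(\tilde z)P^0-D'P^0\big)=\Lambda^0+\sum_{\nu\ge1}r^\nu R_\nu.$$
For $1\le\nu\le K$, put
$$G_\nu=R_\nu+\sum_{0<\mu<\nu}\big(R_\mu Y_{\nu-\mu}-Y_{\nu-\mu}\{G_\mu\}-\omega_{N,\mu}D_\vartheta Y_{\nu-\mu}\big),$$
and solve $D^0Y_\nu-\Lambda^0Y_\nu+Y_\nu\Lambda^0=G_\nu-\{G_\nu\}$. The degree of $R_\nu$ in $\vartheta$ is at most $\nu+2$. So that of $G_\nu$ is at most $3\nu\le M$, and (4.1) suffices.

The frame $\tilde P=P^0(I+\sum r^\nu Y_\nu)$ then solves the second equation in (F2) up to $O(r^{K+1})$, with constant operator
$$\Lambda^0+\sum r^\nu\{G_\nu\}=\tilde\Lambda+B.$$
Here $\tilde\Lambda$ is a model operator, and $B$ maps $\psi$-components to $y$-components. All coefficients are Lipschitz on $\mathcal O_*$ and analytic on a fixed smaller strip.

For normal $j$, the equation for the first-order term of $\tilde P\delta_j$ has a source with harmonics $q=\pm1$ only. Hence that term has only these harmonics, and $\tilde\Omega_j$ has no first-order term. Write
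$$\omega_N=\Omega_N+\zeta_Nr^2+O(r^3),\qquad\tilde\Omega_j=\Omega_j+\zeta_jr^2+O(r^3/j).$$

### 4.2. The coefficients $\zeta_j$

Let $u_\nu=u(z_\nu)$. Orders one and two of (2.1) give
$$u_1=\varphi_Ne^{\mathrm i\vartheta}+\text{c.c.},\qquad u_2=L_0^{-1}(F_2|\varphi_N|^2)+\tfrac12\big(e^{2\mathrm i\vartheta}L_{2\Omega_N}^{-1}(F_2\varphi_N^2)+\text{c.c.}\big).$$
Pair the equation of order three with $\varphi_Ne^{\mathrm i\vartheta}$ and use (2.5). This gives
$$2\lambda_N\zeta_N=\langle F_2u_1u_2+\tfrac16F_3u_1^3,\ \varphi_Ne^{\mathrm i\vartheta}\rangle=T_{NN}.\tag{4.2}$$

The first-order term of the $j$-th Floquet function is
$$\varphi_{j,1}=e^{\mathrm i\vartheta}L^{-1}_{\Omega_j+\Omega_N}(F_2\varphi_j\varphi_N)+e^{-\mathrm i\vartheta}L^{-1}_{\Omega_j-\Omega_N}(F_2\varphi_j\bar\varphi_N).$$
Pairing the second-order Floquet equation with $\varphi_j$ gives
$$2\lambda_j\zeta_j=\langle F_2u_1\varphi_{j,1}+(F_2u_2+\tfrac12F_3u_1^2)\varphi_j,\ \varphi_j\rangle=T_{jN}.\tag{4.3}$$

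By (T) and compactness, $|\zeta_N|$ is bounded below. Let $\tilde{\mathcal O}$ be the image of $\mathcal O_*\times[r_0,2r_0]$ under $(\omega,r)\mapsto\omega'=(\omega,\omega_N)$. Its measure is comparable to $r_0^2$. On it, $r^2$ is a Lipschitz function of $\omega'$, uniformly in $r_0$. Since $\chi_j=\zeta_j/\zeta_N$,
$$\tilde\Omega_j=\Omega_j+\chi_j(\omega_N-\Omega_N)+\big(\text{a function with Lipschitz norm }O(r_0)\big).\tag{4.4}$$

### 4.3. Nondegeneracy and the block $B$

For any symmetric triple over $S'$, define the errors
$$e=D'z-X(z),\qquad R=P^{-1}(X'(z)P-D'P)-\Lambda.$$
The matrix $\mathcal C=P^{-1}(-\mathrm i\partial_{(\theta,\vartheta)}z)$ satisfies
$$(D'-\Lambda-R)\mathcal C=P^{-1}(-\mathrm i\partial_{(\theta,\vartheta)}e).$$
Suppose that $R=B+\hat R$, with $B$ a constant block from $\psi$ to $y$. The mean of the $y$-components gives
$$B\Gamma=-\big[\big(\hat R\,\mathcal C+P^{-1}(-\mathrm i\partial_{(\theta,\vartheta)}e)\big)_y\big].\tag{4.5}$$

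For the approximate triple, column $N$ of $\tilde\Gamma$ is $r\delta_N+O(r^2)$, and the $S\times S$ block is $\Gamma+O(r)$. Thus $\tilde\Gamma^{-1}=O(r^{-1})$, and (4.5) gives $B=O(r^K)$. The errors of $(\tilde z,\tilde P,\tilde\Lambda)$ are therefore $O(r_0^{K-\alpha})$ in Lipschitz norm.

Next put $Z=\tilde P^{-1}\partial_r\tilde z=\delta_{-N}+O(r)$. Differentiating the torus equation in $r$ gives
$$(D'-\tilde\Lambda)Z=-(\partial_r\omega_N)\tilde P^{-1}D_\vartheta\tilde z+O(r^K)=-2\zeta_Nr^2\delta_N+O(r^3).\tag{4.6}$$
Hence $\tilde A[Z_y]=2\zeta_Nr^2\delta_N+O(r^3)$. Since $\tilde A=A\oplus0+O(r)$, we obtain
$$\det\tilde A=2\zeta_Nr^2\det A+O(r^3),\qquad\tilde A^{-1}=O(r^{-2}).\tag{4.7}$$

### 4.4. The new divisors

Let $\hat\Omega$ be defined on a measurable subset of $\tilde{\mathcal O}$. Assume that the functions $j(\hat\Omega_j-\tilde\Omega_j)$ have supremum and Lipschitz constant at most $r_0$. We claim that, for $0<\gamma<1$, outside a set of measure $C\gamma$,
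$$|\omega'\cdot\ell+l\cdot\hat\Omega+p|\ge C^{-1}\gamma^{79}|\ell|^{-\tau'}\tag{4.8}$$
for all $\ell=(k,q)\ne0$ and all admissible $(l,p)$. Here $C$ and $\tau'$ do not depend on $r_0$, $\gamma$ or $\hat\Omega$.

By (4.4), the $\hat\Omega_j$ are uniformly Lipschitz. So Lemma 3, with $\eta=\gamma|\ell|^{-|S'|-2}$, applies to every $\ell$ outside a fixed finite set.

For $j>N$, hypothesis (T) gives $|\chi_j|\le2$, so $\hat\Omega_j$ is $3$-Lipschitz in $\omega_N$. Thus Lemma 3 also applies, in the direction $\omega_N$, when $|q|>M$ and all indices of $l$ exceed $N$.

The remaining cases involve finitely many $\ell$ and are covered by (H). By Lemma 4, we may shrink $\mathcal O_*$ slightly, independently of $r_0$, so that these divisors are bounded below at the old frequencies. They stay bounded below for small $r_0$. This proves the claim.

### 4.5. Newton iteration

We use a standard quadratic scheme, with $\omega'$ fixed. Given a symmetric triple with errors $e$ and $R$, define successively
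$$(D'-\Lambda)W=-P^{-1}e,\qquad z_+=z+PW,$$
$$G=R+P^{-1}\big(X'(z_+)-X'(z)\big)P,$$
$$D'Y-\Lambda Y+Y\Lambda=G-\{G\},\qquad P_+=P(I+Y).$$
Write $\Lambda+\{G\}=\Lambda_++B$, with $\Lambda_+$ a model operator. Direct substitution gives
$$e_+=-PRW-\big(X(z_+)-X(z)-X'(z)PW\big),$$
$$R_+=B+(I+Y)^{-1}\big(GY-Y\{G\}\big).$$
Every term other than $B$ is quadratic in the errors. Identity (4.5), applied to the new triple, shows that $B$ is quadratic too.

Start from the approximate triple. At step $\nu$, impose (4.8) with $\gamma=r_0^32^{-\nu}$, and reduce the strip by a small constant times $2^{-\nu}$. Let $\epsilon_\nu$ be the Lipschitz norm of the errors.

As long as the total correction is at most $r_0^4$, the bounds on $A^{-1}$ and $\Gamma^{-1}$ persist, as do (F4) and the hypothesis of §4.4. Lemma 2 then bounds the correction at step $\nu$ by $C^{\nu+1}r_0^{-\alpha}\epsilon_\nu$, and gives
$$\epsilon_{\nu+1}\le C^{\nu+1}r_0^{-\alpha}\epsilon_\nu^2.$$
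The numbers $x_\nu=C^{\nu+2}r_0^{-\alpha}\epsilon_\nu$ thus satisfy $x_{\nu+1}\le x_\nu^2$. Since $K$ is large, the scheme converges for small $r_0$. The total correction is
$$O(r_0^{K-\alpha})\quad\text{in Lipschitz norm}.\tag{4.9}$$

Finally, impose (4.8) on the limiting frequencies with $\gamma=r_0^3$, and pass to a compact subset. We have removed measure $O(r_0^3)$ from a set of measure comparable to $r_0^2$. The numbers $\kappa'_j=\kappa_j+O(r)$ are positive. So we have a family over $S'$.

Parts 1 and 2 follow from §4.1, (4.4) and (4.9). For the $C^p$ bounds, differentiate (2.1) repeatedly in $x$.

## 5. Estimates uniform in the new amplitude

Primes denote objects of the new family. Write $\ell=(k,q)$ as before.

### 5.1. Division by the new divisors

Every new divisor with $\ell\neq 0$ is at least $cr^{237}|\ell|^{-\tau'}$. If $|q|\le M$, it is also at least $c|\ell|^{-\tau''}$, uniformly in $r$. Indeed, (4.1) gives this when $|\ell|^{-\tau}\ge Cr^2$. Otherwise $r\ge c|\ell|^{-\tau/2}$, and the first bound gives it.

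Write $g=O^\sharp(\delta)$ if $g=O(\delta)$ and, for some absolute $\alpha$ and every $p$,
$$\|g_\ell\|\le C_p\,\delta\,(1+|\ell|)^{-p}\,r^{\min(|q|,M)/4-\alpha}.$$
This class is stable under products, because $\min(|q|,M)$ is subadditive.

It is also stable under division by the new divisors. For $|q|\le M$ no power of $r$ is lost. For $|q|>M$ the loss increases $\alpha$ by $237$, and the factor $r^{M/4}=r^K$ preserves the bound $O(\delta)$. We perform only an absolute number of these operations.

Each of $z'$, $P'^{\pm1}$ and $F_p'$ is a polynomial in $r$ plus $O(r^{K-\alpha})$, and the coefficient of $r^\nu$ has degree at most $3\nu+1$ in $\vartheta$. Hence
$$P'^{\pm1}=O^\sharp(1),\qquad F_p'-F_p=O^\sharp(r).$$
By (2.1), the second estimate holds with any fixed number of $x$-derivatives. Likewise, (2.4) and $\kappa_j'=\kappa_j+O(r^2)$ give
$$\varphi_j'=\varphi_j+r\varphi_{j,1}+r^2\varphi_{j,2},\tag{5.1}$$
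where $\varphi_{j,1}$ and the remainder $\varphi_{j,2}$ are $O^\sharp(1)$ in $L^\infty$ and $O^\sharp(1/j)$ in $L^2$.

Finally, the proof of (2.3) does not use $A^{-1}$. So (2.3) holds for the new family, uniformly in $r$, whenever $g=O^\sharp(\delta)$.

### 5.2. The form $T^1$

Let $\|\xi\|=1$, and put $\Phi=\sum\xi_j|\varphi_j|^2$. We have
$$\sum\xi_je_j^2=\sum\xi_j-\sum\xi_j\cos2jx,\qquad\sum|\xi_j|/j\le C.$$
So (2.5) and (5.1) give $\Phi=O(1)$ and $\Phi'-\Phi=O^\sharp(r)$ in $L^2$. With $g=F_2\Phi$,
$$T^1(\xi)=\langle F_3\Phi,\Phi\rangle+\langle L_0^{-1}g,g\rangle.$$
The first term changes by $O(r)$ when the mode is opened.

For the second term, put $h=L_0^{-1}g$ and
$$u_r=\partial_ru(\tilde z)=u_1+2ru_2+O(r^2).$$
Expand $\langle g',u_r\rangle$ using (5.1). The term of order zero has zero mean in $\vartheta$. The term of order one is computed by (4.3), which gives
$$\langle g',u_r\rangle=2r(T\xi)_N+O(r^2).\tag{5.2}$$

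Differentiating the approximate equation in $r$ gives
$$L_0'u_r=-2(\partial_r\omega_N)D'D_\vartheta u(\tilde z)+O(r^{K-\alpha}).$$
Since $\langle D^0D_\vartheta u_1,u_1\rangle=2\lambda_N$, formula (4.2) yields
$$L_0'u_r=O(r^2),\qquad\langle L_0'u_r,u_r\rangle=-4r^2T_{NN}+O(r^3).\tag{5.3}$$

We claim that, for some real $t=O(1/r)$,
$$(L_0')^{-1}g'=h+tu_r+O(r).\tag{5.4}$$
The function $g'-L_0'h$ is even and is $O^\sharp(r)$. Let $W$ solve (2.2) for the new family, with this source and $\sigma=0$. By (4.7) and (4.9), $[W_y]=O(1/r)$.

Put $Z=P'^{-1}\partial_r\tilde z=\delta_{-N}+O(r)$, and choose $t=O(1/r)$ so that $[(W-tZ)_{-N}]=0$. By (4.6) and (4.9),
$$(D'-\Lambda')(W-tZ)=O^\sharp(r).$$
The $S\times S$ block of $A'$ is $A+O(r)$, so it has a bounded inverse. The mean $\psi$-equations therefore show that the remaining entries of $[(W-tZ)_y]$ are $O(r)$. All other Fourier coefficients are found without inverting $A'$. Thus $W-tZ=O(r)$, which proves (5.4).

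Pair (5.4) with $L_0'u_r$. By (5.2) and (5.3),
$$t=-\frac{(T\xi)_N}{2rT_{NN}}+O(1).$$
Now pair (5.4) with $g'$. The result is
$$(T^1)'(\xi)=T^1(\xi)-(T\xi)_N^2/T_{NN}+O(r).\tag{5.5}$$

### 5.3. The form $T^2$

Let $\sigma=\Omega_j\pm\Omega_k$, $g=g^\pm$ and $h=L_\sigma^{-1}g$. By (2.3), $\sigma h=O(1)$. Also $\sigma'-\sigma=O(r^2)$. Hence, in $L^2$,
$$g'-L'_{\sigma'}h=g'-g+(F_1'-F_1)h-(\sigma'-\sigma)(2D+\sigma+\sigma')h=O^\sharp(r).$$
Applying (2.3) to the new family gives
$$|(b^\pm_{jk})'-b^\pm_{jk}|\le Cr/|j\pm k|.\tag{5.6}$$

The kernel $1/|j-k|$ is not bounded on $\ell^2$, so we need more. We claim that
$$|b^-_{jk}|+|(b^-_{jk})'|\le C/d^2\qquad\text{if }1\le d:=j-k\le k.\tag{5.7}$$
We give the proof for the old family. For the new one, replace $O$ by $O^\sharp$.

In this range, $\sigma=d+O(1/d)$ and
$$g=F_2\big(\cos dx-\cos(j+k)x\big)+O(1/d)\quad\text{in }L^2.$$
Work on the circle, where $F_2$ is odd in $x$. The operator $\mathcal D=D+\mathrm i\partial_x$ has the admissible divisors $\omega\cdot\ell-p$. Since $F_2$ is antiperiodic, we may put $w=\mathcal D^{-1}F_2$. Then
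$$L_\sigma(e^{\mathrm idx}w)=2d\,e^{\mathrm idx}F_2+O(1),$$
$$L_\sigma\big(F_2\cos(j+k)x\big)=-4jk\,F_2\cos(j+k)x+O(k).$$

Let $\tilde h$ be the part that is odd in $x$ of
$$\frac{e^{\mathrm idx}w}{2d}+\frac{F_2\cos(j+k)x}{4jk}.$$
It is antiperiodic and satisfies $L_\sigma\tilde h=g+O(1/d)$. By (2.3), $h=\tilde h+O(1/d^2)$ in $L^2$. Integrating the oscillating terms by parts in $x$, we get
$$b^-_{jk}=\frac{\langle w,F_2\rangle}{4d}+O(1/d^2).$$
Since $F_2$ is real, $\langle w,F_2\rangle$ is the mean of $w\mathcal Dw=\frac12\mathcal D(w^2)$. This mean is zero, which proves (5.7).

Let $\Delta=(T^2)'-T^2$. If $\min(j,k)<|j-k|$, then $j+k<3|j-k|$. So (5.6) and (5.7) give
$$|\Delta_{jk}|\le\frac{Cr}{j+k}+\frac{Cr^{1/2}}{|j-k|^{3/2}}\quad(j\ne k),\qquad|\Delta_{jj}|\le Cr.$$
By Hilbert's inequality and Young's inequality, $\Delta$ has norm $O(r^{1/2})$ on $\ell^2$. Together with (5.5), this proves part 3.

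### 5.4. Convexity

On the circle, with $\mathcal D'=D'+\mathrm i\partial_x$,
$$e^{-\mathrm ijx}L'_\sigma e^{\mathrm ijx}=2j\mathcal D'+(\sigma^2-j^2)+2(\sigma-j)D'+D'^2+\partial_x^2-m-F_1'.$$
Take
$$\sigma=j+\sum_{\nu=1}^3\sigma_\nu j^{-\nu},\qquad\phi=e^{\mathrm ijx}\Big(1+\sum_{\nu=1}^3w_\nu j^{-\nu}\Big).$$
At order $j^{1-\nu}$, the equation $L'_\sigma\phi=0$ reads
$$2\mathcal D'w_\nu+2\sigma_\nu=\text{known terms}.$$
Choose $\sigma_\nu$ to match the mean, and solve for $w_\nu$. All Fourier coefficients are real, so $\sigma_\nu$ is real.

By §5.1, $w_\nu=O^\sharp(1)$ and $\sigma_\nu=O(1)$, and $L_\sigma'\phi=O(j^{-3})$. Also $2\sigma_1=m+\langle F_1',1\rangle\ge m/2$.

Since $L'_{\Omega_j'}\varphi_j'=0$,
$$(\Omega_j'-\sigma)\,\langle(2D'+\Omega_j'+\sigma)\phi,\varphi_j'\rangle=O(j^{-3}).$$
The bracket has modulus $\sqrt2\,j+O(1)$. Hence $\Omega_j'=\sigma+O(j^{-4})$ for large $j$, and
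$$\Omega'_{j+1}-2\Omega_j'+\Omega'_{j-1}=2\sigma_1j^{-3}+O(j^{-4}).$$
This is positive beyond a threshold independent of $r_0$. For the finitely many other $j$, use part 1 and compactness. This completes the proof of Proposition 5. ∎

## 6. Opening all the modes

### 6.1. Convexity excludes resonances

**Lemma 6.** Let $j$ range over a set of integers with least element $N$. Suppose that $x_j>0$ is strictly increasing, and that $y_j$ is a positive, strictly decreasing, strictly convex function of $x_j$. Let $q\ne0$ be an integer, and let $(l,p)$ be admissible with $l$ supported on $j>N$. Then
$$(qx_N+l\cdot x+p,\ qy_N+l\cdot y)\ne(0,0).$$

*Proof.* We may take $q\ge1$. Suppose both entries vanish. The second entry shows that $l$ has more than $q$ negative terms, counted with multiplicity. In particular $p=0$. The first entry then shows that $l$ has a positive term.

Since $|l|_1\le3$, we get $q=1$ and
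$$x_N+x_i=x_j+x_k,\qquad y_N+y_i=y_j+y_k.$$
Here $x_j$ and $x_k$ lie strictly between $x_N$ and $x_i$. This contradicts strict convexity. ∎

**Corollary 7.** Suppose that $\mu_j=\Omega_j-j$, for $j\ge N$, is strictly convex and tends to zero, and that $(M+3)\mu_N<1$. Then $q\Omega_N+l\cdot\Omega+p\ne0$ for $1\le|q|\le M$ and all admissible $(l,p)$ with $l$ supported on $j>N$.

*Proof.* The sequence $\mu_j$ is positive and strictly decreasing. In a vanishing relation, $q\mu_N+l\cdot\mu$ is an integer of modulus less than one, so it is zero. Apply Lemma 6 with $x_j=j$ and $y_j=\mu_j$. ∎

### 6.2. The first mode

Let $\mathbb K=\mathbb Q(m)$, and write $j\sim k$ if $\lambda_j/\lambda_k\in\mathbb K$. Square roots from distinct square classes are linearly independent over $\mathbb K$, since they transform by distinct characters of the Galois group. So every rational relation among $1$ and the $\lambda_j$ splits into one relation for each class. The same holds for the numbers $1/\lambda_j\in\mathbb K\lambda_j$.

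**Lemma 8.** There are infinitely many classes.

*Proof.* If $m$ is transcendental, the numbers $j^2+m$ are distinct irreducibles of $\mathbb Q[m]$, so all classes are distinct.

Suppose that $m$ is algebraic and that there are finitely many classes. Then all $\lambda_j$ lie in one number field. This field has infinitely many primes of degree one. Choose one, with residue field $\mathbb F_p$ and $p$ odd, at which $m$ is a unit.

Every $j^2+m$ reduces to a square. So the set of squares in $\mathbb F_p$ is invariant under a nonzero translation, and hence is all of $\mathbb F_p$. This is absurd. ∎

Fix an integer $a>\max(1,(M+3)m)$ that is the smallest element of its class and has $\lambda_a\notin\mathbb K$. Corollary 7 gives
$$q\lambda_a+l\cdot\lambda\ne0\quad\text{if }1\le|q|\le M,\ \ |l|_1\le3,\ \ \operatorname{supp}l\subset\{j>a\}.\tag{6.1}$$

We open $a$ first. After that we always open the smallest remaining index. Let $S_n$ be the set of the first $n$ indices, so that $S_n=\{1,\dots,n\}$ for $n\ge a$.

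### 6.3. The induction

Put
$$\beta_n=\frac4{4n-1},\qquad Q_n^0(\xi)=\sum\xi_j^2+\beta_n\Big(\sum\xi_j\Big)^2.$$
The family over $\emptyset$ has $Q=Q^0_0$. Since $\beta_{n+1}=\beta_n/(1+\beta_n)$, the Schur complement of $Q^0_n$ in one index is $Q^0_{n+1}$.

Fix $n_0>\max(a,(M+3)(m+10))$. We may assume that $\varepsilon$ is small in terms of $m$, $a$ and $n_0$. Put $\varepsilon_n=\varepsilon(1-2^{-n})$. We construct families over $S_n$, with parameter sets $\mathcal O_n$, that satisfy the following.

- **(I1)** For normal $j\geq 1$, both $j|\Omega_j-\lambda_j|$ and $j\sup_\theta\|(P-I)\delta_{\pm j}\|$ are at most $\varepsilon_n$. For $i\in S_n$, $i|\omega_i-\lambda_i|\le\varepsilon_n$.
- **(I2)** For $n\ge1$, $(1-\varepsilon_n)Q^0_n\le Q\le(1+\varepsilon_n)Q^0_n$.
- **(I3)** For $n\le n_0$, $|\partial_{\omega_i}\Omega_j-\beta_n\lambda_i/\lambda_j|\le C_n\varepsilon$ almost everywhere. Here $C_n$ depends only on $n$, $m$ and $a$.
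- **(I4)** The sequence $(\Omega_j)_{j>\max S_n}$ is strictly convex.
- **(I5)** For $n\ge n_0$ there is $c_n>0$ such that $|\nabla_\omega(\omega\cdot k+l\cdot\Omega)|\ge c_n$ almost everywhere, whenever $k\ne0$ and $|l|_1\le M+3$.

These hold for $n=0$, with $\max\emptyset=0$. Assume that they hold at stage $n$, and let $N$ be the next index. By polarization, (I2) gives
$$|Q_{jk}-\delta_{jk}-\beta_n|\le3\varepsilon,\qquad Q_{jN}/Q_{NN}=\beta_{n+1}+O(\varepsilon)\quad(j\ne N),\tag{6.2}$$
with an absolute constant. This is also true for $n=0$. Since $\beta_{n+1}\le4/3$, hypothesis (T) follows. We now check (H).

**Case $n=0$.** Suppose that $q\lambda_a+l\cdot\lambda+p=0$ with $q\ne0$. If $|q|\le M$, the part of this relation in the class of $a$ contradicts (6.1).

Suppose instead that $l$ involves some $j<a$. Then $j\not\sim a$, and the terms outside the class of $a$, together with $p$, sum to zero. If $|l|_1\ge2$, then $p=0$, and this cancellation needs three terms because the $\lambda_j$ are distinct and positive. So, whatever the value of $|l|_1$, no term of $l$ lies in the class of $a$. This gives $q\lambda_a=0$, a contradiction.

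**Case $1\le n<n_0$.** Here $N$ is the smallest normal index, so only $|q|\le M$ occurs in (H). Put
$$y=q/\lambda_N+\sum_jl_j/\lambda_j,\qquad|y|\le M+3.$$
By (I1) and (I3), the divisor and its gradient are close to
$$\sum_{i\in S_n}k_i\lambda_i+q\lambda_N+l\cdot\lambda+p\qquad\text{and}\qquad(k_i+\beta_n\lambda_iy)_{i\in S_n}.\tag{6.3}$$

Suppose both expressions vanish. We first show that $k=0$.

- If $n\ge2$, then $S_n$ contains $1$ and $a$. Since $\lambda_a/\lambda_1$ is irrational, we get $y=0$ and $k=0$.
- If $n=1$, take the part of $k/\lambda_a+\frac43y=0$ in the class of $a$. All other indices in this class exceed $a$, so $|k|\le4$. The same part of the first expression, with (6.1), gives $k=0$.

So $k=0$, $y=0$ and $q\ne0$. This contradicts Lemma 6 with $x_j=\lambda_j$ and $y_j=1/\lambda_j$.

The second expression in (6.3) is large for large $k$. For the other $k$, Lemma 4 shows that the pairs (6.3) stay a positive distance from zero, and this distance does not depend on $\varepsilon$. For small $\varepsilon$, the true divisor and its gradient therefore vanish together only on a null set. Hence the zero set of the divisor is null, which is (H).

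**Case $n\ge n_0$.** Now $N=n+1$. For $k\ne0$, use (I5). For $k=0$, use Corollary 7, whose hypotheses follow from (I1), (I4) and the choice of $n_0$.

We can therefore apply Proposition 5, with $r_0$ as small as we please. Parts 1 and 4 give (I1) and (I4) at stage $n+1$.

For (I2), note that the Schur complement of a positive form is its minimum over $\xi_N$. So it preserves the inequalities in (I2). For $n=0$ it equals $Q^0_1$ exactly. Since $\|\xi\|^2\le(n+1)Q^0_{n+1}(\xi)$, the error in part 3 is absorbed when $r_0$ is small.

Property (I3) follows from part 2, from (6.2), and from the identity $\beta_n(1-\beta_{n+1})=\beta_{n+1}$.

It remains to prove (I5). At stage $n_0$ it follows from (I3). Indeed, $\lambda_a/\lambda_1$ is irrational, so the compact segment
$$\{(\beta_{n_0}\lambda_iy)_{i\in S_{n_0}}:|y|\le M+3\}$$
has positive distance from the nonzero integer points.

For $n\ge n_0$, estimate (6.2) gives $|\chi_j|\le1/(4(M+3))$. Consider
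$$h=\omega\cdot k+q\omega_N+l\cdot\Omega',\qquad(k,q)\ne0,\quad|l|_1\le M+3.$$
If $q\ne0$, part 2 gives $|\partial_{\omega_N}h|\ge1/2$. If $q=0$, it gives
$$\big(\partial_{\omega_i}+(\partial_{\omega_i}\Omega_N)\partial_{\omega_N}\big)h=\partial_{\omega_i}(\omega\cdot k+l\cdot\Omega)+O(r_0).$$
So (I5) at stage $n$ implies (I5) at stage $n+1$. The induction is complete.

## 7. Proof of Theorem 1

At each stage we may impose finitely many further smallness conditions. We prove the theorem with $2\varepsilon$ in (c), which suffices because $\varepsilon$ can be halved.

**The frequencies.** Let $\mathcal W$ be the set of $\omega\in\mathbb R^{\mathbb N}$ whose restriction to $S_n$ lies in $\mathcal O_n$ for every $n$. Let $\mathbb P_0$ be the unit mass on $\mathcal O_0$. Let $\mathbb P_{n+1}$ be the image of $\mathbb P_n|_{\mathcal O_*}\otimes\mathrm{Unif}[r_0,2r_0]$, restricted to $\mathcal O_{n+1}$.

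Each $\mathbb P_n$ has bounded density. So by Proposition 5 we can make the mass lost at stage $n$ smaller than $2^{-n-2}$.

For $n'>n$, the projections of $\mathcal O_{n'}$ to $\mathcal O_n$ are decreasing compact sets of $\mathbb P_n$-measure at least $1/2$. By compactness, their intersection is the projection of $\mathcal W$. This projection therefore has positive Lebesgue measure. Statement (b) follows from (F5) and (I1).

**The torus.** Fix $\omega\in\mathcal W$. Let $\Psi_n=(u,\omega\cdot\partial_\theta u)$ be the torus of stage $n$. By part 1 of Proposition 5, we can arrange that
$$\|\Psi_{n+1}-\Psi_n\|_{C^{p_0+n+2}}\le\varepsilon2^{-n-1},$$
with derivatives in both $\theta$ and $x$. Then $\Psi_n$ converges uniformly, with each derivative, to a continuous map $\Psi$. Passing to the limit in (1.1) gives (a).

When $N$ is opened, put $\rho_N=rc_N$. Part 1 and (I1) give
$$\|\rho_N^{-1}\partial_{\theta_N}\Psi_{n+1}-\mathbf t_N\|_{\mathcal E}\le\sqrt2\,\varepsilon/N+O(r_0).$$
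The number $\rho_N$ is bounded below on $\mathcal O_{n+1}$. So we can make the term $O(r_0)$ and all later changes of this vector add up to less than $\varepsilon/(2N)$. This proves (c).

**Injectivity.** By (c), the Fourier coefficient of $\Psi$ at $e^{\mathrm i\theta_j}$ is nonzero for every $j$. Suppose that $\Psi(\theta)=\Psi(\theta')$. Uniqueness for (1.1) and density of the orbits give $\Psi(\cdot+\theta-\theta')=\Psi$. Comparing these Fourier coefficients gives $\theta=\theta'$.

Each solution in (a) is a uniform limit of quasi-periodic functions, so it is almost periodic. Its spectrum contains every $\omega_j$, so it is not quasi-periodic.

**The Lagrangian property.** The function $\varpi(\partial_{\theta_i}\Psi_n,\partial_{\theta_j}\Psi_n)$ is conserved along the orbits, since both vectors solve the linearized equation. The orbits are dense, so it is constant. Its mean is zero by integration by parts. Letting $n\to\infty$, we see that the closed span $\mathcal T$ of the vectors $\partial_{\theta_j}\Psi(\theta)$ is isotropic.

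Write $\rho_j^{-1}\partial_{\theta_j}\Psi=\mathbf t_j+h_j$. By (c), $\sum\|h_j\|^2<1$. Hence the operator that sends $\mathbf t_j$ to $\mathbf t_j+h_j$ and fixes each $\mathbf n_j$ is invertible, and
$$\mathcal E=\mathcal T\oplus\overline{\operatorname{span}}\{\mathbf n_j\}.$$

Suppose that $Y=\sum y_j\mathbf n_j$ is $\varpi$-orthogonal to $\mathcal T$. Since $\varpi(\mathbf n_j,\mathbf t_k)=-\delta_{jk}/\lambda_j$ and $\varpi(\mathbf n_j,\mathbf n_k)=0$,
$$\frac{|y_j|}{\lambda_j}=|\varpi(Y,h_j)|\le\|h_j\|\Big(\sum_k\frac{y_k^2}{\lambda_k^2}\Big)^{1/2}.$$
Squaring and summing over $j$ gives $Y=0$. Thus $\mathcal T$ equals its $\varpi$-orthogonal, which proves (d). ∎
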